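# SPECTRA OF GRAPHS OF LARGE GIRTH

Claude

*Autonomous unpublished manuscript*

A graph without short cycles looks locally like its universal covering tree. We show that the eigenvalue distribution of every Hermitian matrix on a graph of girth $g$ is within $50/g$, in Kolmogorov distance, of the density of states of the cover. The order is optimal, and no condition is placed on the degrees or on the entries. A block version gives the optimal general rate in Lück's approximation theorem for free groups, uniformly in complex coefficients. The maximum eigenvalue multiplicity of a graph with $n$ vertices is determined up to $100n/g$.

**1. Introduction.** The spectrum of a large finite graph is often approximated by that of a tree. The tree reproduces the spectral moments of order less than the girth $g$, and one would like to conclude that it also reproduces the number of eigenvalues in every interval. For the adjacency matrix of a regular graph this is true. Sharpening an estimate in [16], Li and Solé [14] bounded the Kolmogorov distance by $C/g$. Their argument also treats biregular graphs, and it has been extended to signs [17] and to random potentials [9] on regular graphs. It combines the Chebyshev–Markov–Stieltjes moment inequalities with known regularity of the limiting measure.

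For a general matrix no such regularity is available, and moments cannot separate mass at a point from mass near it. With bounded integer entries and bounded degrees, Lück's determinant argument controls the nearby mass [1, 15], but only logarithmically. When the $L^2$-Betti number vanishes, Clair and Whyte [6] obtained the rate $1/\log g$ for normalized Betti numbers, and the rate $g^{-\alpha+\varepsilon}$ when the Novikov–Shubin invariant $\alpha$ is positive. The invariant can be arbitrarily small. For free abelian covering groups they obtained the rate $1/g$ by a separate argument. For a fixed group-ring matrix with complex coefficients, convergence was proved in [11] without a rate. To our knowledge, it has been open whether the Kolmogorov distance tends to zero uniformly in the entries, even for cubic graphs.

We will show that the bound $C/g$ holds for all Hermitian matrices on all graphs of girth $g$, with an absolute constant. The moments of the matrix are replaced by the power sums of an auxiliary matrix, which depends on the point at which eigenvalues are counted. Its eigenvalues are complex, but they satisfy a quadratic moment inequality in which the entries no longer appear.

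Section 2 sets out the model, and Section 3 states the main bounds. The auxiliary matrix will be introduced in Section 4. In Section 5 we will treat free groups, and in Section 6 eigenvalue multiplicities and random graphs. Section 7 lists remaining questions. The proofs are deferred to Section 8.

**2. The covering model.** Let $G$ be a finite simple graph with $n$ vertices. Unless stated otherwise, $g\ge3$ is an integer and $G$ has no cycle shorter than $g$. Attach a space $\mathbb C^{d_v}$ to each vertex $v$. A *matrix on $G$* is a Hermitian block matrix $H=(H_{uv})$ with $H_{uv}=0$ whenever $u$ and $v$ are distinct and nonadjacent. It is *scalar* if all $d_v=1$. The diagonal is unrestricted.

Let $T$ be the universal cover of $G$, taken componentwise. The blocks of $H$ lift to a bounded self-adjoint operator $H_T$. Choose a lift $\tilde v$ of each vertex and define the unnormalized density of states by

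$$\nu_T(A)=\sum_v\operatorname{tr}\,[1_A(H_T)]_{\tilde v\tilde v}.$$

Let $\nu_H$ be the counting measure of the eigenvalues of $H$. Both measures have mass $\sum_vd_v$. With $N_H$ and $N_T$ their distribution functions, the quantity of interest is

$$D(H)=\sup\{|N_H(x)-N_T(x)|:x\in\mathbb R\}.$$

In the scalar case, $D(H)/n$ is the Kolmogorov distance of the normalized measures.

A closed walk shorter than $g$ lifts to a closed walk, so $\nu_H$ and $\nu_T$ have the same moments of orders $0,\ldots,g-1$. This fact alone yields no useful uniform bound.

LEMMA 2.1. *Given $g$ and $\varepsilon>0$, there are a scalar $H$ on a graph of girth $g$ and a positive measure $\nu$, with the same moments of orders $0,\ldots,g-1$ as $\nu_T$, such that*

$$\sup_x|\nu((-\infty,x])-N_T(x)|\ge(1/2-\varepsilon)n.$$

**3. Uniform bounds.** The measure $\nu_H$ is much closer to $\nu_T$ than its moments require.

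THEOREM 3.1. *For every scalar $H$ on $G$, $D(H)\le 50n/g$.*

The order cannot be improved. The adjacency matrix of a cycle of length $n=g$ has a double eigenvalue, while $\nu_T$ is a multiple of the arcsine law and has no atom. Hence $D(H)\ge1=n/g$.

Because $T$ is a forest, the phases of the off-diagonal entries of a scalar $H_T$ can be removed by a diagonal unitary. Therefore two scalar matrices on $G$ with the same diagonal and the same moduli have counting functions that differ by at most $100n/g$.

There is a corresponding result for blocks of any size.

THEOREM 3.2. *For every $H$ on $G$, with the sum taken over the edges,*

$$D(H)\le\frac{17}{g}\sum_{\{u,v\}}\operatorname{rank}H_{uv}.$$

A few short cycles can also be tolerated.

THEOREM 3.3. *Let $G$ be any finite simple graph in which some set of $\tau$ vertices meets every cycle shorter than $g$. For every scalar $H$ on $G$, $D(H)\le50n/g+2\tau$.*

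**4. Power sums.** We will express $N_H-N_T$ as a sum of arguments.

Fix $z$ with $\eta=\operatorname{Im}z>0$. Let $\Gamma_w$ be the diagonal block of $(H_T-z)^{-1}$ at $\tilde w$. For a directed edge $uw$, delete a lift of this edge from $T$ and restrict $H_T$ to the branch on the side of $w$. Let $\Gamma_{uw}$ be the diagonal block of the resolvent of this restriction at its root, and put $K_{uw}=-\Gamma_{uw}H_{wu}$. The Schur complement formula gives

$$\Gamma_w^{-1}=H_{ww}-z+\sum_{c\sim w}H_{wc}K_{wc},\qquad \Gamma_{uw}^{-1}=\Gamma_w^{-1}-H_{wu}K_{wu}.\tag{4.1}$$

Write $\operatorname{Im}M=(M-M^*)/(2i)$ and $Y_{uw}=-\operatorname{Im}\Gamma_{uw}^{-1}$. As $\Gamma_{wc}^*Y_{wc}\Gamma_{wc}=\operatorname{Im}\Gamma_{wc}\ge0$, we obtain the familiar current identity

$$Y_{uw}=\eta I+\sum_{c\sim w,\ c\ne u}K_{wc}^*Y_{wc}K_{wc}\ \ge\ \eta I.\tag{4.2}$$

Consider vectors $\phi=(\phi_{uw})$ indexed by the directed edges of $G$, with $\phi_{uw}\in\mathbb C^{d_w}$. The nonbacktracking matrix $B=B(z)$ is defined by

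$$(B\phi)_{wc}=K_{wc}\sum_{u\sim w,\ u\ne c}\phi_{uw}.$$

Let $\lambda_j=\lambda_j(z)$ be its eigenvalues, listed with algebraic multiplicity. They need not lie in the unit disc. They do, however, avoid a ray.

LEMMA 4.1. *No $\lambda_j$ belongs to $[1,\infty)$.*

This allows the principal logarithm to be used term by term.

LEMMA 4.2. *For every $z$ in the upper half-plane,*

$$\int\operatorname{Log}(x-z)\,d(\nu_H-\nu_T)(x)=\sum_j\operatorname{Log}(1-\lambda_j).$$

The exponential of this identity is known in the scalar case. It combines the Ihara-type formula in [2] with the Floquet formula in [4]; see also [13]. Exponentiation loses multiples of $2\pi i$, and with them the eigenvalue count. Lemma 4.1 recovers this information.

Let $r=\lfloor(g-1)/2\rfloor$. For a polynomial $q(\zeta)=\sum q_k\zeta^k$, write $\|q\|^2=\sum|q_k|^2$.

LEMMA 4.3. *With $\kappa=2\sum_{\{u,v\}}\operatorname{rank}H_{uv}$,*

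$$\sum_j\lambda_j^k=0,\qquad k=1,\ldots,2r,\tag{4.3}$$

$$\sum_j|q(\lambda_j)|^2\le\kappa\|q\|^2\qquad\text{if }q(0)=0\text{ and }\deg q\le r.\tag{4.4}$$

*If $H$ is scalar, then (4.4) also holds with $\kappa=8n$.*

The last step is an inequality of the Erdős–Turán type [7] for points that are not confined to the unit circle.

LEMMA 4.4. *If finitely many $\lambda_j\in\mathbb C\setminus[1,\infty)$ satisfy (4.3) and (4.4), then*

$$\Big|\sum_j\operatorname{Arg}(1-\lambda_j)\Big|\le\frac{3\pi\kappa}{\{r(r+1)\}^{1/2}}.$$

**5. Free groups.** We now consider the rate in Lück approximation.

Let $F$ be a free group with a fixed finite basis. Let $a=\sum_wa_ww$ be a finite sum over $w\in F$, with complex $d\times d$ coefficients satisfying $a_{w^{-1}}=a_w^*$. Let $\ell$ be the total length of the words with $a_w\ne0$.

Suppose that $F$ acts on a finite set $\Omega$, with permutation representation $\pi$. Let $\Phi_\Omega(x)$ be the proportion of eigenvalues of $\sum_wa_w\otimes\pi(w)$ that are at most $x$. Let $\Phi$ be the spectral distribution function of $a$ in the regular representation, with respect to the normalized von Neumann trace.

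THEOREM 5.1. *If no nontrivial reduced word shorter than $g$ fixes a point of $\Omega$, then*

$$\sup_x|\Phi_\Omega(x)-\Phi(x)|\le17\ell/g.$$

The bound depends neither on $d$ nor on the coefficients. It applies to ranks and signatures, since these are determined by the distribution function.

For example, consider a finite complex and a regular cover with deck group $F$. Let $\Lambda$ be a normal subgroup of finite index whose nontrivial elements have length at least $g$, and let $b_q(\Lambda)$ be the $q$th Betti number of the corresponding finite cover. Applied to the Laplacian at $x=0$, Theorem 5.1 gives

$$\Big|\frac{b_q(\Lambda)}{[F:\Lambda]}-b_q^{(2)}\Big|\le\frac Cg,$$

where $C$ does not depend on $\Lambda$. Thus the rate found in [6] for free abelian groups holds for free groups, whatever the Novikov–Shubin invariant and whether or not $b_q^{(2)}$ vanishes. The covers of a circle show that the order is optimal in general.

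**6. Applications.** The first application concerns the minimum rank problem [8]. Let $M(G)$ be the largest multiplicity of an eigenvalue of a real symmetric matrix whose nonzero off-diagonal entries correspond exactly to the edges of $G$. The minimum rank of $G$ is $n-M(G)$. With $t(\cdot)$ the number of components that are trees, define

$$s(G)=\max_W\{t(G-W)-|W|\},$$

where $W$ ranges over all sets of vertices.

THEOREM 6.1. *$s(G)\le M(G)\le s(G)+100n/g$. The same holds if complex Hermitian matrices are allowed.*

For a forest we may let $g$ go to infinity, and we recover a form of the theorem in [12]. For a Hamiltonian graph $s(G)=0$, so that no choice of nonzero edge weights and of a diagonal can produce a multiplicity above $100n/g$.

The second application concerns the Erdős–Rényi graph. The entries may be chosen after the graph has been observed.

THEOREM 6.2. *Let each edge on $n$ vertices be present independently with probability $c/n$, where $c=c_n\in[2,n]$. With probability tending to one, every scalar $H$ on the resulting graph satisfies*

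$$D(H)/n\le101\log c/\log n.$$

**7. Discussion.** The best constant in Theorem 3.1 lies between 1 and 50. We have not tried to optimize it.

Our comparison is between a weighted graph and its own universal cover. We do not know whether the rate $1/g$ persists between two weighted graphs of girth $g$ that merely have the same distribution of neighborhoods of radius about $g/2$. The proof also uses the tree structure of the cover in an essential way, and it does not determine the rate for other covering groups.

**8. Proofs.** Inner products are conjugate-linear in the first argument. The space on which $B$ acts is given the Hilbert norm

$$\|\phi\|_Y^2=\sum_{uw}\langle\phi_{uw},Y_{uw}\phi_{uw}\rangle.$$

Sums over $uw$ run over directed edges.

PROOF OF LEMMA 2.1. Let $G$ consist of at least $1/\varepsilon$ disjoint cycles of length $g$. Let $H$ have zero diagonal, weight one on the edges of the first cycle and weight $\theta>0$ on the other edges. If $\sigma$ is the arcsine law on $[-2,2]$ and $\sigma_\theta$ is its dilation by $\theta$, then $\nu_T=g\sigma+(n-g)\sigma_\theta$, which has no atom.

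The Hankel moment matrices of $\sigma$ are positive definite. Hence there is a unique real polynomial $p$ of degree less than $g$ for which $\nu=g(1+p)\sigma+(n-g)\delta_0$ has the required moments. Its coefficients go to zero with $\theta$, so $\nu$ is positive for small $\theta$. The atom at zero forces a discrepancy of at least $(n-g)/2$. □

PROOF OF LEMMA 4.1. Suppose that $\phi=tB\phi$ with $0<t\le1$, and put $\psi_w=\sum_{u\sim w}\phi_{uw}$. Then

$$\phi_{wc}=tK_{wc}(\psi_w-\phi_{cw}),\tag{8.1}$$

or equivalently,

$$\Gamma_{uw}^{-1}\phi_{uw}=-tH_{wu}(\psi_u-\phi_{wu}).\tag{8.2}$$

Sum (8.2) over $u\sim w$. By (4.1) and (8.1), the left side becomes

$$(H_{ww}-z)\psi_w+\sum_{c\sim w}H_{wc}K_{wc}(\psi_w-\phi_{cw})=(H_{ww}-z)\psi_w+t^{-1}\sum_{c\sim w}H_{wc}\phi_{wc}.$$

It follows that

$$(H_{ww}-z)\psi_w+t\sum_{u\sim w}H_{wu}\psi_u+(t^{-1}-t)\sum_{u\sim w}H_{wu}\phi_{wu}=0.\tag{8.3}$$

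Let $J=\operatorname{Im}\sum_{wu}\langle\psi_w,H_{wu}\phi_{wu}\rangle$. Pair (8.3) with $\psi_w$, sum over $w$ and take imaginary parts. As $H$ is Hermitian,

$$(t^{-1}-t)J=\eta\sum_w\|\psi_w\|^2.\tag{8.4}$$

Next, pair (8.2) with $\phi_{uw}$ and sum over directed edges. The sum $\sum_{uw}\langle\phi_{uw},H_{wu}\phi_{wu}\rangle$ is real, because opposite edges contribute conjugate terms. Taking imaginary parts gives $-\|\phi\|_Y^2=tJ$.

If $\phi\ne0$, then $J<0$, and (8.4) forces $\psi=0$. But then $J=0$ by its definition, a contradiction. □

PROOF OF LEMMA 4.2. Write $B=KP-\Delta$, where

$$(P\phi)_w=\sum_{u\sim w}\phi_{uw},\qquad(K\xi)_{wc}=K_{wc}\xi_w,\qquad(\Delta\phi)_{wc}=K_{wc}\phi_{cw}.$$

By (4.1),

$$I-K_{wu}K_{uw}=\Gamma_{wu}\Gamma_u^{-1},\qquad(I-K_{wu}K_{uw})^{-1}K_{wu}=-\Gamma_uH_{uw}.\tag{8.5}$$

The matrix $I+\Delta$ is a direct sum over undirected edges. The summand for $\{u,w\}$ has determinant $\det(I-K_{wu}K_{uw})\ne0$. If $\phi=(I+\Delta)^{-1}K\xi$, then solving the two equations of this edge and using (8.5) yields

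$$\phi_{wu}=-\Gamma_uH_{uw}(\xi_w-K_{uw}\xi_u).$$

Hence $(\xi-P\phi)_u=\Gamma_u((H-z)\xi)_u$ by (4.1). Since

$$\det(I-B)=\det(I+\Delta)\det\{I-P(I+\Delta)^{-1}K\},$$

we obtain

$$\det(I-B)=\det(H-z)\prod_u\det\Gamma_u\prod_{\{u,w\}}\det(I-K_{wu}K_{uw}).$$

Differentiate in $z$. By (4.1), the logarithmic derivative of $\det\Gamma_u$ is

$$\operatorname{tr}\Gamma_u-\sum_{w\sim u}\operatorname{tr}(\Gamma_uH_{uw}K_{uw}').$$

By (8.5), that of the factor for $\{u,w\}$ is

$$\operatorname{tr}(\Gamma_uH_{uw}K_{uw}')+\operatorname{tr}(\Gamma_wH_{wu}K_{wu}').$$

The edge terms cancel. The logarithmic derivative of $\det(I-B)$ is therefore $\sum_u\operatorname{tr}\Gamma_u-\operatorname{tr}(H-z)^{-1}$, which is the derivative of the integral in the lemma.

By Lemma 4.1 and the continuity of eigenvalues, $\sum_j\operatorname{Log}(1-\lambda_j(z))$ is continuous in the upper half-plane. It is a logarithm of the holomorphic function $\det(I-B)$, so it is holomorphic. The two sides of the asserted identity thus differ by a constant. Both go to zero as $z=i\eta$ goes to infinity, because $\|\Gamma_{uw}\|\le1/\eta$ and because $\nu_H$ and $\nu_T$ have compact supports and equal masses. □

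PROOF OF LEMMA 4.3. A closed nonbacktracking walk contains a cycle. Hence $\operatorname{tr}B^k=0$ for $1\le k<g$, which proves (4.3).

Call $\phi$ *separated* if the directed edges in its support have distinct terminal vertices. Call it *rooted* if these edges have a common initial vertex. By (4.2), $\|B\phi\|_Y\le\|\phi\|_Y$ for separated $\phi$.

As $2r<g$, the nonbacktracking walks of lengths $1,\ldots,r$ from a given vertex have distinct endpoints. If $\phi$ is rooted, then $\phi,B\phi,\ldots,B^{r-1}\phi$ therefore have disjoint supports, and all their linear combinations are separated. Consequently, for rooted $\phi$ and $\deg p\le r-1$,

$$p(B)\phi\text{ is separated}\quad\text{and}\quad\|p(B)\phi\|_Y\le\|p\|\,\|\phi\|_Y.\tag{8.6}$$

Write $q(\zeta)=\zeta p(\zeta)$, so that $\|q\|=\|p\|$. We will use Schur's inequality: the sum of the squared moduli of the eigenvalues of a matrix is at most its squared Hilbert–Schmidt norm.

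The subspace $\mathcal U=\bigoplus_{uw}\operatorname{range}K_{uw}$ contains the range of $B$, so restriction to $\mathcal U$ preserves the nonzero eigenvalues. Its dimension is $2\sum_{\{u,v\}}\operatorname{rank}H_{uv}$. Choose an orthonormal basis of $\mathcal U$ in which each vector $e$ is supported on a single directed edge. Then $Be$ is rooted and $\|Be\|_Y\le1$, so $\|q(B)e\|_Y\le\|q\|$ by (8.6). This proves (4.4) with $\kappa=\dim\mathcal U$.

Now let $H$ be scalar. Put

$$Y_w=\eta+\sum_{c\sim w}|K_{wc}|^2Y_{wc},\qquad\alpha_{wc}=K_{wc}(Y_{wc}/Y_w)^{1/2}.$$

Then $\sum_{c\sim w}|\alpha_{wc}|^2<1$ and $Y_{uw}=Y_w(1-|\alpha_{wu}|^2)$. Let $e_{uw}$ be $Y_{uw}^{-1/2}$ times the coordinate vector of $uw$. These vectors form an orthonormal basis, and

$$Be_{uw}=(1-|\alpha_{wu}|^2)^{-1/2}\sum_{c\sim w,\ c\ne u}\alpha_{wc}e_{wc}.$$

With $(f_w)$ the standard basis of $\mathbb C^n$, define

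$$Lf_w=\sum_{c\sim w}\alpha_{wc}e_{wc},\qquad Re_{uw}=\begin{cases}(1-|\alpha_{wu}|^2)^{-1/2}f_w,&|\alpha_{wu}|^2\le1/2,\\0,&\text{otherwise},\end{cases}$$

and let $C=B-LR$. All the vectors $Lf_w$ and $Ce_{uw}$ are rooted.

If $|\alpha_{wu}|^2\le1/2$, then $Ce_{uw}=-(1-|\alpha_{wu}|^2)^{-1/2}\alpha_{wu}e_{wu}$. Otherwise $Ce_{uw}=Be_{uw}$, which has norm at most one. In both cases $\|Ce_{uw}\|_Y^2\le2|\alpha_{wu}|^2$. Hence

$$\|L\|_{\rm HS}^2\le n,\qquad\|C\|_{\rm HS}^2\le2n.$$

Also $\|R\phi\|^2\le2\|\phi\|_Y^2$ for separated $\phi$.

Factor $B=A_1A_2$, where

$$A_1(\xi,\phi)=L\xi+2^{-1/2}C\phi,\qquad A_2\phi=(R\phi,2^{1/2}\phi).$$

The columns of $A_1$ are rooted and $\|A_1\|_{\rm HS}^2\le2n$, while $\|A_2\phi\|^2\le4\|\phi\|_Y^2$ for separated $\phi$. By (8.6),

$$\|A_2p(B)A_1\|_{\rm HS}^2\le8n\|p\|^2.$$

The matrices $A_2p(B)A_1$ and $p(B)A_1A_2=q(B)$ have the same nonzero eigenvalues, with multiplicities. Schur's inequality gives (4.4) with $\kappa=8n$. □

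PROOF OF LEMMA 4.4. Let $\rho=r(r+1)$ and

$$Q(\zeta)=\frac2\rho\sum_{k=1}^rk\zeta^k,\qquad S(\zeta)=\frac{1-Q(\zeta)}{1-\zeta}.$$

The coefficients of $Q$ are nonnegative and sum to one. Thus $S$ is a polynomial of degree $r-1$ with coefficients in $[0,1]$, and

$$\frac1{1-\zeta}=S(\zeta)\{1+Q(\zeta)\}+\frac{Q(\zeta)^2}{1-\zeta}.$$

For $\lambda\notin[1,\infty)$, $\operatorname{Log}(1-\lambda)=-\int_0^1\lambda(1-t\lambda)^{-1}dt$. As a polynomial in $\lambda$, the expression $\lambda S(t\lambda)\{1+Q(t\lambda)\}$ has degree at most $2r$ and no constant term. By (4.3),

$$\sum_j\operatorname{Arg}(1-\lambda_j)=-\sum_j\int_0^1\operatorname{Im}\frac{\lambda_jQ(t\lambda_j)^2}{1-t\lambda_j}\,dt.\tag{8.7}$$

Note that $Q^2=|Q|^2+2iQ\operatorname{Im}Q$ and that $|\operatorname{Im}Q(\zeta)|\le|1-\zeta|\,|S(\zeta)|$. Therefore

$$\Big|\operatorname{Im}\frac{\lambda Q(t\lambda)^2}{1-t\lambda}\Big|\le|Q(t\lambda)|^2\frac{|\operatorname{Im}\lambda|}{|1-t\lambda|^2}+2|Q(t\lambda)|\,|\lambda S(t\lambda)|.$$

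Moreover,

$$\int_0^1\frac{|\operatorname{Im}\lambda|}{|1-t\lambda|^2}\,dt=|\operatorname{Arg}(1-\lambda)|\le\pi$$

and, since $Q(0)=0$,

$$\max_{0\le t\le1}|Q(t\lambda)|^2\le2\int_0^1|Q(t\lambda)|\,|\lambda Q'(t\lambda)|\,dt.$$

The absolute value of (8.7) is thus at most $2\pi I_1+2I_2$, where

$$I_1=\sum_j\int_0^1|Q(t\lambda_j)|\,|\lambda_jQ'(t\lambda_j)|\,dt,\qquad I_2=\sum_j\int_0^1|Q(t\lambda_j)|\,|\lambda_jS(t\lambda_j)|\,dt.$$

For fixed $t$, (4.4) applies to each of $Q(t\zeta)$, $\zeta Q'(t\zeta)$ and $\zeta S(t\zeta)$. The first two give

$$\sum_j\int_0^1|Q(t\lambda_j)|^2dt\le\frac{4\kappa}{\rho^2}\sum_{k=1}^r\frac{k^2}{2k+1}\le\frac\kappa\rho,$$

$$\sum_j\int_0^1|\lambda_jQ'(t\lambda_j)|^2dt\le\frac{4\kappa}{\rho^2}\sum_{k=1}^r\frac{k^4}{2k-1}\le\frac{4\kappa}{\rho^2}\sum_{k=1}^rk^3=\kappa.$$

By the Cauchy–Schwarz inequality, $I_1\le\kappa\rho^{-1/2}$. Similarly,

$$I_2\le\frac{2\kappa}\rho\int_0^1t\Big(\sum_{k=1}^rk^2t^{2k-2}\Big)^{1/2}\Big(\sum_{k=1}^rt^{2k-2}\Big)^{1/2}dt.$$

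To bound the integrand, fix $t>0$ and let $Z$ take the values $k=1,\ldots,r$ with probabilities proportional to $t^{2k-2}$. The law of $Z-i+1$ given $Z\ge i$ is that of $Z$ given $Z\le r-i+1$, and so has mean at most $EZ$. It follows that

$$\tfrac12EZ^2\le\sum_{i=1}^rE(Z-i+1)_+\le EZ\sum_{i=1}^r\Pr(Z\ge i)=(EZ)^2.$$

Hence

$$I_2\le\frac{2^{3/2}\kappa}\rho\int_0^1\sum_{k=1}^rkt^{2k-1}dt=\frac{2^{1/2}\kappa}{r+1}\le2^{1/2}\kappa\rho^{-1/2}.$$

The lemma follows because $2\pi+2^{3/2}<3\pi$. □

PROOF OF THEOREMS 3.1 AND 3.2. Let $x$ be an atom of neither $\nu_H$ nor $\nu_T$. In Lemma 4.2, take imaginary parts at $z=x+i\eta$ and let $\eta$ go to zero. By dominated convergence, the left side tends to $-\pi\{N_H(x)-N_T(x)\}$. Lemmas 4.1, 4.3 and 4.4 bound the right side uniformly in $\eta$. Such points $x$ are dense and the distribution functions are right-continuous. As $g\le2r+2$, we conclude that

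$$D(H)\le\frac{3\kappa}{\{r(r+1)\}^{1/2}}\le\frac{6\kappa}g\Big(1+\frac1r\Big)^{1/2}.$$

With $\kappa=2\sum\operatorname{rank}H_{uv}$, this proves Theorem 3.2, since $12\sqrt2<17$.

In the scalar case take $\kappa=8n$. If $g>50$, then $r\ge25$ and $48(1+1/r)^{1/2}<50$. If $g\le50$, then Theorem 3.1 follows from $D(H)\le n$. □

PROOF OF THEOREM 3.3. Obtain $H^\circ$ by setting to zero the entries on all edges that meet the given $\tau$ vertices. Deleting an edge with zero entry does not change the density of states, so $D(H^\circ)\le50n/g$.

The quadratic forms of $H$ and $H^\circ$ agree on a subspace of codimension $\tau$. By the minimax principle, their counting functions differ by at most $\tau$. For the same reason, those of their lifts to a cover of degree $k$ differ by at most $k\tau$.

The graph $G$ has finite covers of arbitrarily large girth ([5], Section 2). Divide by $k$ and apply Theorem 3.1 along such covers. This shows that the functions $N_T$ associated with $H$ and $H^\circ$ also differ by at most $\tau$. The triangle inequality completes the proof. □

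PROOF OF THEOREM 5.1. We use a Hermitian form of the standard linearization that goes back to [10]. Let $\mathcal S$ consist of the empty word $1$ and all terminal segments of the reduced words with $a_w\ne0$. Then $m=|\mathcal S|-1\le\ell$.

Introduce variables $y_w$, $w\in\mathcal S$, and $\mu_w$, $w\in\mathcal S\setminus\{1\}$, all in $(\mathbb C^d)^\Omega$. For fixed real $x$, let $H$ be the matrix of the Hermitian form

$$\operatorname{Re}\sum_{w\in\mathcal S}\langle y_1,a_wy_w\rangle-x\|y_1\|^2+2\operatorname{Re}\sum_{sw\in\mathcal S\setminus\{1\}}\langle\mu_{sw},\,y_{sw}-\pi(s)y_w\rangle,$$

where $s$ denotes the first letter of the reduced word $sw$.

Substitute $\hat y_{sw}=y_{sw}-\pi(s)y_w$. Then $y_w-\pi(w)y_1$ is linear in $\hat y$, and the terms coupling $y_1$ to $\hat y$ can be absorbed by adding a linear function of $y_1$ to $\mu$. Thus $H$ is congruent to the direct sum of $\sum_wa_w\otimes\pi(w)-x$ and a nonsingular form with $md|\Omega|$ eigenvalues of each sign. By Sylvester's law of inertia,

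$$N_H(0)=d|\Omega|\{\Phi_\Omega(x)+m\}.$$

When the coordinates are grouped by points of $\Omega$, $H$ is a matrix on the Schreier graph of the action. This graph is simple and has no cycle shorter than $g$. Each of the $m$ constraints contributes, at each point, a block of rank at most $d$ to one edge. The sum of the edge ranks is therefore at most $md|\Omega|$.

On every component of the universal cover, the lifted operator is the same translation-invariant operator on the Cayley tree. Hence $\Psi(x)=N_T(0)/(d|\Omega|)-m$ does not depend on the action. By Theorem 3.2,

$$|\Phi_\Omega(x)-\Psi(x)|\le17m/g.$$

Since $F$ is residually finite, there are actions with $g$ going to infinity. Along them $\Phi_\Omega$ converges uniformly to $\Psi$. It also converges weakly to $\Phi$, because the spectra are uniformly bounded and each moment is eventually equal to that of $\Phi$. Both limits are right-continuous, so $\Psi=\Phi$. □

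PROOF OF THEOREM 6.1. Given $W$, choose a real symmetric matrix with entry $-1$ on each edge whose restriction to $G-W$ is the Laplacian of $G-W$. This restriction has nullity at least $t(G-W)$. Extend its null vectors by zero. The rows in $W$ impose at most $|W|$ further conditions, so $M(G)\ge s(G)$.

For the upper bound we use Aomoto's formula [3], in the form of Theorem 3.1 in [5]. Let $H$ be scalar, with nonzero entries on the edges of a connected graph, and let $x$ be an atom of $\nu_T$. The formula states that there is a vertex set $A$ inducing a forest such that

$$\nu_T(\{x\})=t(G[A])-|\partial A|,$$

where $\partial A$ is the set of vertices outside $A$ with a neighbor in $A$.

The components of $G[A]$ are components of $G-\partial A$, so $\nu_T(\{x\})\le s(G)$. This also holds when $x$ is not an atom, as $s(G)\ge0$, and for disconnected graphs by additivity. By Theorem 3.1,

$$\nu_H(\{x\})\le\nu_T(\{x\})+2D(H)\le s(G)+100n/g.\qquad\square$$

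PROOF OF THEOREM 6.2. Let $g=\lceil\log n/(2\log c)\rceil$. The assertion is trivial if $g<3$. Otherwise the expected number of cycles shorter than $g$ is at most

$$\sum_{k=3}^{g-1}\frac{c^k}{2k}\le c^{g-1}\le n^{1/2}.$$

With probability at least $1-n^{-1/4}$, there are at most $n^{3/4}$ such cycles. Choose one vertex from each. Theorem 3.3 then gives, for all $H$ simultaneously,

$$D(H)/n\le100\log c/\log n+2n^{-1/4},$$

which is at most $101\log c/\log n$ for large $n$. □
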